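# Pointwise convergence of multiple ergodic averages along fractional powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that multiple ergodic averages along $\lfloor n^{c_1}\rfloor,\dots,\lfloor n^{c_k}\rfloor$ converge almost everywhere, for all distinct positive non-integer exponents and any number of commuting transformations. The case of two functions and one transformation is a problem of Frantzikinakis. The main step is a multilinear Weyl inequality with a single major arc.

## 1. Introduction

Fix distinct positive non-integers $c_1,\dots,c_k$. Let $T_1,\dots,T_k$ be commuting invertible measure-preserving transformations of a probability space $(Y,\mu)$, and put
$$\mathcal A_N(f_1,\dots,f_k)(y)=\frac1N\sum_{n\le N}\prod_{i=1}^k f_i\big(T_i^{\lfloor n^{c_i}\rfloor}y\big).$$
Frantzikinakis [F1, F2] proved mean convergence, following work of Bergelson and Håland Knutson [BH]. He asked for pointwise convergence when $k=2$ and $T_1=T_2$ [F3, Problem 24; the numbering varies between versions]. He noted that all cases with both exponents greater than 1 were open.

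To my knowledge, the best previous pointwise results are the following.

- The case $k=1$ is due to Wierdl [W]; see also [BKQW]. O'Keeffe [O] treated one function composed with $T_1^{\lfloor n^{c_1}\rfloor}\cdots T_k^{\lfloor n^{c_k}\rfloor}$.
- Donoso, Koutsogiannis and Sun [DKS] treated the case where all $c_i<1$.
- Daskalakis [D] treated the iterates $(\lfloor n^c\rfloor,-\lfloor n^c\rfloor)$ for $1<c<23/22$. Mousavi [M] treated distinct-degree polynomials along a single Piatetski-Shapiro sequence.
- Integer polynomials of distinct degrees were handled by Krause, Mirek and Tao [KMT] for $(n,P(n))$, and by Kosz, Mirek, Peluse, Wan and Wright [KMPWW] in general.

We solve the problem for every $k$ and for commuting transformations. Let $\mathcal I_i$ be the $\sigma$-algebra of $T_i$-invariant sets.

**Theorem 1.** If $f_i\in L^{p_i}(\mu)$ and $\sum_i1/p_i<1$, then
$$\mathcal A_N(f_1,\dots,f_k)\longrightarrow\prod_{i=1}^k\mathbb E(f_i\mid\mathcal I_i)\quad\text{almost everywhere.}$$

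**Theorem 2.** There are $C,c>0$, depending only on the exponents, such that for 1-bounded $f_i$, any $m\le k$, $2\le M\le N$ and any integer $|h|\le N^{c_m}/M$,
$$\|\mathcal A_N(f_1,\dots,f_m-f_m\circ T_m^h,\dots,f_k)\|_{1}\le C\exp(-(\log M)^c).$$

Theorem 2 also makes the fractional-power case of the Szemerédi theorem of [F2] quantitative.

**Corollary 3.** If $E\subset\{1,\dots,M\}^k$ contains no configuration $x,\ x+\lfloor n^{c_1}\rfloor e_1,\dots,x+\lfloor n^{c_k}\rfloor e_k$ with $n\ge1$, then $|E|\ll M^k(\log M)^{-c}$ for some $c>0$ depending only on the exponents.

**Method.** The key idea of [O] is that non-polynomial sequences of distinct growth have only one major arc, at the origin. This is proved there by removing the floors and applying a sublevel set estimate. Theorem 2 is a multilinear form of that statement.

The difficulty is that van der Corput's method controls Gowers norms only at scales far below $N^{c_i}$. We raise the scale by an induction on the smoothness of the functions (Section 5). This lets us replace all the functions by piecewise nilsequences. We then lower their step (Section 7), using a sublevel set estimate whose loss of scale does not depend on the degree (Section 6).

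We borrow PET induction from Bergelson [B], Taylor expansion on short intervals from [F1], and concatenation from [TZ, KKL]. The dual–difference interchange comes from [PP], and the exchange of roles between two functions from [FK]. Sublevel sets play a similar role in [CDR]. The deep external inputs are the theorems of Leng [L] and Leng, Sah and Sawhney [LSS], stated in Section 3.

## 2. The model estimate

Adding a function equal to 1, we may assume $k\ge2$. Let $X=(\mathbb R/4\mathbb Z)^k$ with Haar probability measure, and let $\gamma_i(t)=t^{c_i}$. For real $N\ge2$ and $\mathbf f=(f_0,\dots,f_k)$, put
$$\Lambda(\mathbf f)=\Lambda_N(\mathbf f)=\frac1N\sum_{N/2<n\le N}\int_X f_0(x)\prod_{i=1}^k f_i\big(x+\gamma_i(n/N)e_i\big)\,dx.$$
Let $\Lambda^{m,u}(\mathbf f)$ be the same expression with $f_m$ replaced by $f_m-f_m(\cdot+ue_m)$.

**Theorem 4.** Fix an integer $A\ge1$ and $\alpha>0$. There is $c>0$ with the following property. If $f_0,\dots,f_k$ are 1-bounded, $f_i$ is $N^A$-Lipschitz in $x_i$ for each $i\ge1$, and $|u|\le N^{-\alpha}$, then
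$$|\Lambda^{m,u}(\mathbf f)|\ll\exp(-(\log N)^c)\qquad(1\le m\le k).$$

**Conventions.** In Sections 2–8, $N\to\infty$ along a sequence, and we pass to subsequences freely. *Fixed* and $O(1)$ mean independent of $N$.

The letter $Q$ denotes a quantity with $2\le Q\le\exp((\log N)^{o(1)})$. It may change at each occurrence, and it is uniform in auxiliary parameters such as points of $X$. Note that $Q=N^{o(1)}$, and that $Q^{(\log Q)^{O(1)}}$ is again such a quantity.

A number is *large* if its modulus is at least $1/Q$. It is *negligible* if it is $O(N^{-\delta})$ for a fixed $\delta>0$. The same words apply to sets through their measure. To prove Theorem 4, it suffices to show that $\Lambda^{m,u}(\mathbf f)$ cannot be large along any sequence.

**Box averages.** Let a real vector space act on a probability space by measure-preserving maps, written additively. For a probability measure $\nu$ on the vector space, put $\nu*f=\int f(\cdot+h)\,d\nu(h)$. Let $\tilde\nu$ be the law of the difference of two independent samples from $\nu$. Write $\Delta_hf=f(\cdot+h)\bar f$, and let $\mathcal C$ denote conjugation. Define
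$$[f]_{\nu_1,\dots,\nu_s}=\mathbb E_{h_l\sim\tilde\nu_l}\int\Delta_{h_1}\cdots\Delta_{h_s}f=\mathbb E_{h_1,\dots,h_{s-1}}\|\nu_s*\Delta_{h_1}\cdots\Delta_{h_{s-1}}f\|_2^2 .$$
We use three standard facts about 1-bounded functions.

**(B1)** The box average is symmetric in the $\nu_l$, and its $2^s$-th root is a translation-invariant seminorm. If it is large, it stays large when a measure is appended.

**(B2)** We have $[f]_{\dots,\nu*\nu'}\le[f]_{\dots,\nu'}$. Hence $[f]_{\dots,\nu}\le[f]_{\dots,\nu'}+O(\|\nu*\nu'-\nu\|_{TV})$.

**(B3)** Let $h_l\sim\nu_l$ be independent, and let $G_l(h)$ be 1-bounded and independent of $h_l$. Then
$$\Big|\mathbb E_hF(h)\prod_lG_l(h)\Big|^{2^s}\le\mathbb E_{h^0,h^1}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}F(h^\omega),\qquad h^\omega=(h_l^{\omega_l})_l.$$
In particular, $|\mathbb E_h\int f(x+\sum_l h_l)\prod_lG_l(x,h)\,dx|^{2^s}\le[f]_{\nu_1,\dots,\nu_s}$.

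Let $v[L]$ be the law of $nv$, with $n$ uniform in $[L]=\{1,\dots,\lfloor L\rfloor\}$. Let $\sigma_{j,b}$ be the uniform measure on $[0,N^{-b}]e_j$. We write $[f]_{j,b,s}$ for the box average with $s$ copies of $\sigma_{j,b}$.

## 3. Nilfunctions

We use the definitions of [L, §2]. A *nilfunction of step at most $r$* on a real interval is a function $F(g(y)\Gamma)$ such that:

- $G/\Gamma$ is a nilmanifold of step at most $r=O(1)$, dimension at most $\log Q$ and complexity at most $Q$, with Mal'cev basis adapted to the lower central series $(G_{(i)})$;
- $F$ is 1-bounded and $Q$-Lipschitz;
- $\log g$ is a polynomial of degree at most $d_0=O(1)$.

Such a $g$ is polynomial for the filtration $G_i=G_{(\lceil i/d_0\rceil)}$. The *speed* is $\sup|g'g^{-1}|$. A *nilsequence* is the restriction of a nilfunction to the integers.

We use the following known results, stated in our conventions.

**(N1)** [L, Appendix B]. The complexity bounds are preserved by products, and by subgroups and quotients of rational height at most $Q$. They hold whenever the Lie algebra has a basis with structure constants of height at most $Q$ in which $q\mathbb Z^{\dim G}\subset\log\Gamma\subset q^{-1}\mathbb Z^{\dim G}$, for some integer $q\le Q$. These operations, and left translation by an element of size at most $Q$, multiply Lipschitz constants by at most $Q$. Each coset of $\Gamma$ has a representative of size at most $Q$.

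**(N2)** [L, Appendix A]. Up to any prescribed uniform error of the form $1/Q$, $F$ is a sum of at most $Q$ functions that are 1-bounded, $Q$-Lipschitz and have a *vertical frequency* $\chi$ of size at most $Q$. This means that $F(zx)=e^{2\pi i\chi(z)}F(x)$ for $z\in G_{(r)}$.

**(N3)** [LSS, Theorem 1.2 and Lemma B.5]. A 1-bounded function with large $U^s[L]$ norm, $s=O(1)$, has large correlation with a nilsequence. Conversely, large correlation with a nilsequence implies a large $U^s[L]$ norm, where $s$ depends only on the step and degree.

**(N4)** [L, main theorem]. Suppose that $G$ has step $r$, that $F$ has a nonzero vertical frequency $\chi$ of size at most $Q$, and that $F(g(n)\Gamma)$ has large mean on an interval of at least $N^{1/2}$ integers. Then there are at most $\dim G$ horizontal characters $\eta:G\to\mathbb R$ of size at most $Q$ such that:

- on that real interval, each $\eta\circ g$ is within $Q$ of an integer-valued polynomial of degree $O(1)$;
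- $\chi([w_1,\dots,w_r])=0$ whenever $w_1,\dots,w_r$ lie in the joint kernel of these characters.

Fix a nonzero smooth function $w$ with $0\le w\le1$, compactly supported in $(0,1)$. The next lemma is a variant of the lifting in [GTZ, Appendix C].

**Lemma 5.** If $\psi$ is a nilsequence, then $w(\{y\})\psi(\lfloor y\rfloor)$ is a nilfunction on $\mathbb R$ of speed at most $Q$.

*Proof.* Write $\psi(n)=F(g(n)\Gamma)$, with filtration $(G_i)$ and $G_0=G$. Let $\mathcal P=\exp(\bigoplus_j\mathfrak g_jy^j)$ be the group of polynomial maps, and let $\mathcal P_\Gamma$ consist of those that send $\mathbb Z$ into $\Gamma$. Put $\tilde G=\mathcal P\rtimes\mathbb R$ and $\tilde\Gamma=\mathcal P_\Gamma\rtimes\mathbb Z$, where $S^tpS^{-t}=p(\cdot+t)$.

Give $\mathfrak g_iy^j$ weight $2i-j$ for $i\ge\max(j,1)$, and give the generator of $S^t$ weight 1. Brackets add weights, so $\tilde G$ has step $O(1)$. By the Baker–Campbell–Hausdorff formula, the monomial basis together with this generator satisfies the condition in (N1).

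The formula $\tilde F(S^tp\tilde\Gamma)=w(t)F(p(0)\Gamma)$, for $0\le t<1$, defines a $Q$-Lipschitz function. Finally, $S^yg\tilde\Gamma=S^{\{y\}}g(\cdot+\lfloor y\rfloor)\tilde\Gamma$, and the path $y\mapsto S^yg$ has speed at most $Q$. ∎

Partition $\mathbb R/4\mathbb Z$ into intervals of length $\rho$, a power of 2, starting from any point. An *$i$-cell* is a segment in $X$ parallel to $e_i$ whose $i$-th coordinate runs over one of these intervals.

Call $f$ *$(i,\epsilon)$-structured* if, for such a partition with $N^{-\epsilon}/Q\le\rho\le QN^{-\epsilon}$, it is a nilfunction of speed at most $QN^A$ on each $i$-cell. By subdivision, it is then $(i,\epsilon')$-structured for every $\epsilon'>\epsilon$. We always select nilfunctions from a countable family, so the selections can be made measurably.

**Lemma 6.** Let $f$ be 1-bounded and $QN^A$-Lipschitz in $x_j$, and fix $0<b<1$.

(a) If $[f]_{j,b,s}$ is large, then $\int f\psi$ is large for some $(j,b)$-structured $\psi$.

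(b) Let $J$ be an interval of length $\asymp N^{-\theta}$, with $0<\theta<b$ fixed. Suppose that, for a large set of $x$, the function $y\mapsto f(x+ye_j)$ has large correlation on $J$ with a nilfunction. Then $[f]_{j,b,s}$ is large for some $s=O(1)$.

*Proof.* (a) Assume $s\ge2$, by (B1). Take $\rho=QN^{-b}$, with $Q$ so big that cubes leaving a cell contribute less than half of $[f]_{j,b,s}$. Then $\rho^{-1}[f1_J]_{j,b,s}$, computed on the line, is large for a large set of cells $J$.

After the other variables are integrated, the integrand is nonnegative in each $h_l$. We may therefore majorise the measures $\tilde\sigma_{j,b}$, one at a time, by $Q/\rho$ times Lebesgue measure. So the normalised $U^s(J)$ norm of $f$ is large.

Sample $f$ at a sufficiently fine spacing $1/(QN^A)$, and apply (N3) and Lemma 5. This gives a nilfunction of speed at most $QN^A$ that correlates with $f$ on $J$. By approximation, it can be taken from a countable family. Multiply it by a constant so that the correlation has large positive real part, and take $\psi=0$ on the other cells.

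(b) Apply (N3) on arbitrarily fine grids. For a large set of $x$, the $U^s(J)$ norm of $f(x+ye_j)$ is large. By (B2) on the line, we may shorten each of its $s$ directions to $\sigma_{j,b}$. Removing the cutoffs to $J$ at the shifted points costs $O(N^{\theta-b})$. What remains is the mean over $J$ of the nonnegative function $\mathbb E_h|\sigma_{j,b}*\Delta_{h_1}\cdots\Delta_{h_{s-1}}f|^2$. Now integrate in $x$. ∎

**Types and control.** Fix $R\subset[k]$, $\mathbf a\in(0,A]^R$ and $\epsilon>0$. A tuple $\mathbf f$ of 1-bounded functions has *type* $(R,\mathbf a,\epsilon)$ if

- $f_i$ is $QN^{a_i}$-Lipschitz in $x_i$ for $i\in R$, and
- $f_i$ is $(i,\epsilon)$-structured for $i\in[k]\setminus R$.

For a given type, slot $m\in R$ is *controlled at $b$* if $[f_m]_{m,b,s}$ is large whenever $\Lambda(\mathbf f)$ is large. Here $s$ may depend on the fixed data, including the bounds for steps and degrees. By (B2), control at $b$ implies control at every $b'>b$.

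## 4. Control at small scales

**Proposition 7.** Consider a type $(R,\mathbf a,\epsilon)$, and let $a=\max_i a_i$. Suppose that $d\ge1$ is an integer, $\epsilon<\theta\le1/(k+1)$ and $(d+1)\theta>a$. Then each $m\in R$ is controlled at every $b>d\theta$.

*Proof.* Suppose that $\Lambda(\mathbf f)$ is large.

**Step 1: localisation.** Cut the range of summation into blocks $n_0+[L]$, where $L=\lfloor N^{1-\theta}\rfloor$. Let $\Omega$ be the set of points $t=n_0/N$, with uniform measure.

Since $\theta>\epsilon$, outside a negligible set of $(x,t)$ each structured function is evaluated inside a single cell. Replace its $\gamma_i$ by a Taylor polynomial of high fixed degree. By the speed bound, the product of the structured factors is then a nilsequence in $n\in[L]$, up to negligible error.

For $j\le k$, put
$$B_j(t)=\Big\lfloor N^\theta\tbinom{c_j}{d}t^{c_j-d}\Big\rfloor,\qquad\beta_j(t)=N^{-d-\theta}B_j(t)e_j.$$
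The binomial coefficient is nonzero because $c_j\notin\mathbb Z$. Let $p_j(n)$ be the degree $d$ Taylor polynomial of $\gamma_j(t+n/N)e_j$, with its leading coefficient rounded to $\beta_j(t)$. The total error is $O(N^{-(d+1)\theta})e_j$, which has negligible effect on $f_j$ for $j\in R$. By (N3), for some $r=O(1)$,
$$\mathbb E_{t\in\Omega}\int_X\Big\|\prod_{j\in R}f_j(x+p_j(\cdot))\Big\|_{U^r[L]}^{2^r}dx\quad\text{is large.}\tag{1}$$

Let $W$ be the space of maps $\Omega\to\mathbb R^k$. It acts on $X\times\Omega$ by $(x,t)\mapsto(x+v(t),t)$, and we regard the $p_j$ as $W$-valued polynomials. Call such a polynomial *positive* if it has degree $e\ge1$ and leading coefficient
$$\tau\Big(\beta_m-\sum_{j\ne m}\pi_j\beta_j\Big),\qquad\pi_j\ge0,\quad\sum_j\pi_j\le1,\quad L^{d-e}/Q\le\tau\le QL^{d-e}.\tag{2}$$
A sum of two positive polynomials is positive. If $q$ is positive of degree at least 2 and $L/Q\le h\le QL$, then $q(n+h)-q(n)$ is positive.

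**Step 2: PET induction.** We show that
$$\mathbb E_t[f_m]_{v_1(t)[L'],\dots,v_s(t)[L']}\quad\text{is large,}\tag{3}$$
where $s=O(1)$, $L'=L/Q$, and each $v_l$ has the form (2) with $e=1$.

Consider a large expression
$$\frac1L\sum_{n\in I}\int_{X\times\Omega}\prod_{q\in\mathcal F}f_q(\cdot+q(n)).\tag{4}$$
Here $I\subset[L]$ is an interval, the $f_q$ are 1-bounded, and $\mathcal F$ is an indexed family of at least two polynomials. We require a member $q_*$ such that $f_{q_*}$ is $f_m$ or $\bar f_m$, and $q_*-q$ is positive for every other member $q$.

*The linear case.* Suppose that each $q_*-q$ is linear, with slope $v_q$. Translate $x$ by $-q_*(n)$. Then substitute $n\to n+\sum_qn_q$ and $x\to x+\sum_qn_qv_q$, and average over $n_q\in[L']$. If $L/L'$ is big enough, the expression stays large. For $q\ne q_*$, the factor $f_q$ does not depend on $n_q$. So (B3) gives (3).

*The case $d=1$.* Expand (1). For a large set of $h\in[-L,L]^r$ we obtain a large linear expression (4), with functions $\Delta_{h_1\beta_j}\cdots\Delta_{h_r\beta_j}f_j$ attached to $p_j$ and the function 1 attached to the zero polynomial. Apply the linear case to the differenced $f_m$. By nonnegativity, we may average the result over $h$ against the law of differences from $[2L]^r$. This appends $r$ copies of $\beta_m[2L]$. Shortening them by (B2) gives (3).

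*The case $d\ge2$.* Expand (1). By the symmetries of the cube and pigeonholing, fix $h_1,\dots,h_r\in[L/Q,L]$ for which the inner average is large. This gives (4) for the family of all $p_j(n+\omega\cdot h)$, with $q_*=p_m(n+\sum_lh_l)$. No member is constant, and $q_*$ has maximal degree. We maintain these two properties.

Suppose that $e=\max_q\deg(q_*-q)\ge2$. Among the members of least degree, choose $q_0$ to maximise $\deg(q_*-q_0)$. Then $\deg(q_*-q_0)=e$, and $\deg(q-q_0)\le e$ for all $q$.

Translate $x$ by $-q_0(n)$, and use Cauchy–Schwarz on $X\times\Omega$ to remove the factors with $q-q_0$ constant. For some $h\in[L/Q,L]$ we obtain a large expression (4) whose family consists of the nonconstant polynomials $(q-q_0)(n)$ and $(q-q_0)(n+h)$. Its distinguished member is $(q_*-q_0)(n+h)$. The new differences are
$$(q_*-q)(n+h)\quad\text{and}\quad(q_*-q)(n)+\big[(q_*-q_0)(n+h)-(q_*-q_0)(n)\big],$$
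and these are positive.

The number of distinct leading coefficients is unchanged in degrees above $\deg q_0$, and drops by one in degree $\deg q_0$. The family at most doubles in size. Hence we reach the linear case after $O(1)$ steps.

**Step 3: recovering the direction $e_m$.** Let $v$ have the form (2) with $e=1$, and fix $0<\delta<\min(\theta,(b-d\theta)/2)$. The function $\det(t_p^{c_j-d})_{p,j\le k}$ is analytic and not identically zero. So, outside a negligible set of $(t_1,\dots,t_k)\in\Omega^k$, the integer matrix $B=(B_j(t_p))$ satisfies $|\det B|\ge N^{k\theta-\delta}$. Its cofactors give integers $n_p=O(N^{(k-1)\theta})$ with
$$v^*:=\sum_pn_pv(t_p)=\tau N^{-d-\theta}(\det B)\,e_m.$$
Put $L^*=LN^{-(k-1)\theta-\delta}$. Since $(k+1)\theta\le1$,
$$|v^*|\le QN^{-(d+1)\theta},\qquad L^*|v^*|\ge N^{-d\theta-2\delta}/Q.$$

Let $f$ be 1-bounded and $QN^a$-Lipschitz in $x_m$. In a box average of $f$, we may replace $v(t_1)[L']*\cdots*v(t_k)[L']$ by $v^*[L^*]$, using (B2). The Lipschitz bound lets us replace this by the uniform measure on $[0,L^*]v^*$. By (B2), we may replace that by $\sigma_{m,b}$. Each replacement decreases the box average by at most a negligible amount.

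**Step 4: concatenation.** Suppose that $\mathbb E_t[f]_{\nu_{1,t},\dots,\nu_{s,t}}$ is large. Here $t$ is any random parameter, and the $\nu_{l,t}$ with $l<s$ are progressions of length $L/Q$. Cauchy–Schwarz in $x$ shows that
$$\mathbb E_{t,t'}\mathbb E_{h,h'}\int\prod_{\omega\ne0}\mathcal C^{|\omega|}\big(f(x+\omega\cdot h)\overline{f(x+\omega\cdot h')}\big)\,dx$$
is large, where $h_l\sim\tilde\nu_{l,t}$ and $h'_l\sim\tilde\nu_{l,t'}$.

For $l<s$, let $\nu^-_{l,t}$ be $\nu_{l,t}$ shortened by a sufficiently big factor $Q$. Take $z_l\sim\nu^-_{l,t}$ and $z_l'\sim\nu^-_{l,t'}$, and substitute
$$x\to x+\sum_{l<s}(z_l+z'_l),\qquad h_l\to h_l-z_l,\qquad h'_l\to h'_l-z'_l.$$
The expression stays large. Every factor now omits one of the new variables, except the two factors with $\omega=(0,\dots,0,1)$. By (B3),
$$\mathbb E_{t,t'}[f]_{(\nu^-_{l,t})_{l<s},\,(\nu^-_{l,t'})_{l<s},\,\nu_{s,t}*\nu_{s,t'}}\quad\text{is large.}\tag{5}$$

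We now show by induction on $s$ that (3), for any $f$ as in Step 3, implies that $[f]_{m,b,s'}$ is large for some $s'=O(1)$. Apply (5) a total of $\lceil\log_2k\rceil$ times. The last measure becomes a convolution over at least $k$ independent parameters $t_p$, and Step 3 replaces it by $\sigma_{m,b}$.

The other measures form blocks of $s-1$ progressions, each block depending on its own $t_p$. Treat these blocks one at a time: expand the remaining directions as differences of $f$, apply the inductive hypothesis to the differenced functions, and average using nonnegativity. ∎

Put $\kappa=1/(2k+2)$.

**Corollary 8.** Let $\epsilon\le\lambda\le\kappa$ and $m\in R$.

(a) If $a>2\lambda$, then $m$ is controlled at $a-\lambda/2$.

(b) If $a\le2\epsilon$, then $m$ is controlled at every $b>\epsilon$.

*Proof.* For (a), take $d+1=\lfloor a/\lambda\rfloor$, and take $\theta$ slightly above $a/(d+1)\in[\lambda,3\lambda/2)$. For (b), take $d=1$ and $\theta$ slightly above $\epsilon$. ∎

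## 5. Raising the scale

**Lemma 9.** Fix a type $(R,\mathbf a,\epsilon)$, a slot $j\in R$ and $0<\epsilon'<1$. Assume one of the following.

(i) Slot $j$ is controlled at $\epsilon'$.

(ii) Slot $j$ is controlled at some $b\in(0,a_j)$, and it is controlled at $\epsilon'$ in the type obtained by lowering $a_j$ to $b$.

Let $\Lambda^*$ be $\Lambda$ or any $\Lambda^{m,u}$. If $\Lambda^*(\mathbf f)$ is large, then it remains large when $f_j$ is replaced by a suitable $(j,\epsilon')$-structured function.

*Proof.* A *dual function* is a function $N^{-1}\sum_{N/2<n\le N}D_n$, where
$$D_n(x)=f_0\big(x-\gamma_j(n/N)e_j\big)\prod_{i\ne0,j}f_i\big(x-\gamma_j(n/N)e_j+\gamma_i(n/N)e_i\big)$$
for some tuple of the given type. For $i\ne j$, the condition on $f_i$ is preserved by taking products of $O(1)$ conjugates and translates of $f_i$ in the direction $e_j$.

Write $\Lambda^*(\mathbf f)=2\int f_jD^\circ$, where $D^\circ$ is half of a dual function or half of a difference of two. Let $\sigma$ be uniform on $[0,1/(QN^{a_j})]e_j$. For $Q$ big enough, $\int f_j\,(\sigma*D^\circ)$ is large.

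Put $D=\tilde\sigma*D^\circ$. Then $\int\bar DD^\circ=\|\sigma*D^\circ\|_2^2$ is large, and $D$ is $QN^{a_j}$-Lipschitz in $x_j$. So we may apply the control hypothesis with $\bar D$, or a translate of it, in slot $j$. In case (i), $[D]_{j,\epsilon',s}$ is large. In case (ii), $[D]_{j,b,s}$ is large, and we apply the following claim $s$ times.

*Claim.* Assume (ii), and let $\nu_1,\dots,\nu_r$ be probability measures on $\mathbb Re_j$, with $0\le r=O(1)$. If $[D]_{\nu_1,\dots,\nu_r,\sigma_{j,b}}$ is large, then it stays large when $\sigma_{j,b}$ is replaced by $O(1)$ copies of $\sigma_{j,\epsilon'}$.

Take $h_l\sim\tilde\nu_l$. Write $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_r}$ and $g_h=\tilde\sigma_{j,b}*\overline{\Delta_hD}$. The hypothesis says that $\mathbb E_h\int g_h\,\Delta_hD$ is large.

The only factor of $\Delta_hD(x)$ that depends on every $h_l$ is $D(x+\sum_lh_l)$. By linearity and pigeonholing, we may replace this one factor by a dual function. Apply (B3), for each $x$ and $n$, to $F(h)=D_n(x+\sum_lh_l)g_h(x)$. We find that
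$$\mathbb E_{h^0,h^1}\Lambda(\mathbf f^{h^0,h^1})\quad\text{is large.}$$
Here each slot $i\ne j$ contains a product of conjugates and $e_j$-translates of one function, and slot $j$ contains $G=\prod_\omega\mathcal C^{|\omega|}g_{h^\omega}$. The function $G$ is $O(N^b)$-Lipschitz in $x_j$. So these tuples have the lowered type, and $\mathbb E_{h^0,h^1}[G]_{j,\epsilon',s'}$ is large for some $s'=O(1)$.

The function $G$ is an average, over shifts $z=(z_\omega)$, of
$$G_z=\prod_\omega\mathcal C^{|\omega|+1}\Delta_{h^\omega}D(\cdot+z_\omega).$$
By (B1), we can fix $z$ and $h^1$ so that $\mathbb E_{h^0}[G_z]_{j,\epsilon',s'}$ is large. Only one factor of $G_z$ depends on every $h^0_l$, namely $\bar D(\cdot+z_0+\sum_lh^0_l)$. Expand the box average and apply (B3) in $h^0$. This shows that the box average of $D$ along $\tilde\nu_1,\dots,\tilde\nu_r$ and $s'$ copies of $\sigma_{j,\epsilon'}$ is large. The claim follows from (B2).

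In both cases, Lemma 6(a) now gives a $(j,\epsilon')$-structured $\psi$ with $\int\psi D$ large. Some translate of $\psi$ then has large integral against $D^\circ$. ∎

**Proposition 10.** If $\epsilon<\kappa$ and all $a_i<1$, then each $m\in R$ is controlled at every $\epsilon'>\epsilon$.

*Proof.* We may assume $\epsilon'<\kappa$. We induct on $|R|$.

Suppose that $R=\{m\}$, and fix $\theta\in(\epsilon,\epsilon')$. Localise as in Step 1 of Proposition 7. We obtain an interval $I$ of length $\asymp N^{-\theta}$ such that, for a large set of $x$, the sequence $f_m(x+\gamma_m(n/N)e_m)$ has large correlation on $NI$ with a nilsequence $\psi_x$.

Since $a_m<1$, moving $n$ by at most 1 changes this value of $f_m$ negligibly. So $f_m(x+\gamma_m(t)e_m)$ has large correlation on $I$ with $w(\{Nt\})\psi_x(\lfloor Nt\rfloor)$. By Lemma 5, this is a nilfunction of speed at most $QN$. Substitute $y=\gamma_m(t)$, freeze the Jacobian, and replace $\gamma_m^{-1}$ by a Taylor polynomial of high fixed degree. The errors are negligible, and Lemma 6(b) gives control at $\epsilon'$.

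Now let $|R|\ge2$. For fixed $R$ and $\epsilon$, we use a second induction, on $\sum_i\lceil2a_i/\epsilon\rceil$. Choose $j$ with $a_j$ maximal. If $a_j\le2\epsilon$, apply Corollary 8(b).

Otherwise, Corollary 8(a) controls $j$ at $a_j-\epsilon/2$. Fix $\epsilon''\in(\epsilon,\epsilon')$. By the second inductive hypothesis and Lemma 9(ii), we may replace $f_j$ by a $(j,\epsilon'')$-structured function. The first inductive hypothesis then controls every $m\in R\setminus\{j\}$ at $\epsilon'$.

Since $\epsilon'$ was arbitrary, such a slot $m$ is also controlled at $\epsilon''$. Return to the original tuple, and use Lemma 9(i) to make $f_m$ structured. The first inductive hypothesis now controls $j$ at $\epsilon'$. ∎

## 6. A sublevel set estimate

Fix a partition into $i$-cells of length $\rho$ for each $i$. Partition $(1/2,1]$ into intervals $I$ of equal length $\ell\le\rho$, and give the pairs $(x,I)$ the product probability measure. Call $(x,I)$ *regular* if each $x+\gamma_i(I)e_i$ lies in a single $i$-cell.

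Let $\phi_i:X\to\mathbb R$ be measurable, and a polynomial of degree at most $d_0=O(1)$ on each $i$-cell. No regularity in the other variables is assumed. Put
$$\Phi(x,t)=\sum_i\phi_i(x+\gamma_i(t)e_i).$$
For a regular pair, let $M(x,I)$ be the maximum over $i$ of the supremum of $|\partial_i\phi_i|$ on the corresponding $i$-cell. Call the pair *$K$-resonant* if $|\Phi(x,t)-P(Nt)|\le K$ on $I$ for some integer-valued polynomial $P$ of degree $O(1)$.

**Lemma 11.** There is $C_0\ge2$, **depending only on $A$ and the exponents $c_i$**, with the following property. Suppose that $\rho=N^{-\epsilon+o(1)}$ with $0<\epsilon<1/(2C_0)$, that $2\le K\le Q$, that $\ell\ge\rho/K$, and that $|\partial_i\phi_i|\le KN^A$. Then, for some $C=O(1)$:

(a) the $K$-resonant pairs with $M>K^C\rho^{-C_0}$ have measure at most $1/K$;

(b) if at most two of the $\phi_i$ are nonzero, the same holds with $\rho^{-1}$ in place of $\rho^{-C_0}$.

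*Proof.* **Removing $P$.** Consider a resonant pair. Replacing the $\gamma_i$ by Taylor polynomials of high fixed degree changes $\Phi$, and any fixed number of its derivatives, by $O(1)$. Markov's inequality therefore gives, for fixed $r\ge1$ and $t\in I$,
$$|\partial_t^r(\Phi(x,t)-P(Nt))|\le K^{O(1)}\rho^{-r},\qquad|\partial_t^r\Phi(x,t)|\ll M\rho^{1-r}.$$
Hence
$$|P^{(r)}(Nt)|\le K^{O(1)}(1+M\rho)(\rho N)^{-r}.\tag{6}$$
The top derivative of a nonconstant integer-valued polynomial is a nonzero integer. Since $\rho N\ge N^{1/2}$, it follows that $\deg P<r_0:=2A+1$. Thus
$$|\partial_t^r\Phi(x,t)|\le K^{O(1)}\rho^{-r}\qquad(r\ge r_0\text{ fixed}).\tag{7}$$

**A polynomial left inverse.** Define polynomials in $\zeta$ by
$$H_{r,i}(t_0;\zeta)=\partial_t^{r-1}\Big[\gamma_i'(t)e^{\zeta(\gamma_i(t)-\gamma_i(t_0))}\Big]_{t=t_0}.$$
With $\xi_i(x)=(\partial_i\phi_i)(x+\gamma_i(t_0)e_i)$, the chain rule gives
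$$\partial_t^r\Phi(x,t_0)=\sum_iH_{r,i}(t_0;\partial_i)\xi_i(x).\tag{8}$$

For every $\zeta\in\mathbb C^k$, the matrix $(H_{r,i}(1;\zeta_i))_{r\ge r_0,\,i\le k}$ has rank $k$. Otherwise a nontrivial combination $\sum_i\alpha_it^{c_i-1}e^{\zeta_it^{c_i}}$ would be a polynomial near $t=1$, and hence on $(0,\infty)$. But as $t\to0^+$ it is asymptotic to a nonzero multiple of a non-integer power of $t$, which is impossible.

By Hilbert's Nullstellensatz, finitely many $k\times k$ minors generate the unit ideal of $\mathbb C[\zeta_1,\dots,\zeta_k]$. Cramer's rule then gives $r_1$ and polynomials $S_{i,r}$ such that
$$\sum_{r=r_0}^{r_1}S_{i,r}(\zeta)H_{r,j}(t_0;\zeta_j)=\delta_{ij}\tag{9}$$
for $t_0=1$. Since $H_{r,i}(t_0;\zeta)=t_0^{c_i-r}H_{r,i}(1;t_0^{c_i}\zeta)$, we obtain (9) for each $t_0\in[1/2,1]$, with the same degrees and uniformly bounded coefficients. Set $C_0=r_1+\max\deg S_{i,r}$.

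**Proof of (a).** Suppose that the set in (a) has measure greater than $1/K$. Fix an interval $I$, an interior point $t_0\in I$, and a cube of side $\rho$ on which its section has density at least $1/K$. Take this cube from the product of the cell partitions shifted by $-\gamma_i(t_0)$. Then $\xi_i$ is a polynomial in $x_i$ on the cube.

By Hölder's inequality, a random product grid with $d_0+1$ points in each coordinate lies in the section with probability at least $K^{-(d_0+1)^k}$. So the section contains such a grid whose points are $K^{-O(1)}\rho$-separated in each coordinate.

Let $\tilde\xi_i$ be the polynomial of degree at most $d_0$ in each variable that interpolates $\xi_i$ on this grid. It agrees with $\xi_i$ along each grid line in direction $e_i$. By (8), the polynomial
$$\Psi_r=\sum_iH_{r,i}(t_0;\partial_i)\tilde\xi_i$$
equals $\partial_t^r\Phi(\cdot,t_0)$ on the grid. Lagrange interpolation and (7) give $|\partial^\alpha\Psi_r|\le K^{O(1)}\rho^{-r-|\alpha|}$ on the cube, for $r_0\le r\le r_1$.

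By (9), $\tilde\xi_i=\sum_rS_{i,r}(\partial)\Psi_r$. Hence $M\le K^{O(1)}\rho^{-C_0}$ at the grid points. This is a contradiction for $C$ big enough.

**Proof of (b).** Suppose that only $\phi_i$ and $\phi_j$ can be nonzero, and that (b) fails. By (a) with $2K$ in place of $K$, there is a set of resonant pairs of measure at least $1/(2K)$ on which $K^C/\rho<M\le N^{1/2}$. For these pairs, (6) forces $P$ to be constant. So $|\partial_t\Phi|\le K^{O(1)}/\rho$ on $I$.

By the Remez inequality, one of the two terms of $\partial_t\Phi$ has modulus at least $K^{-O(1)}M$ on half of $I$. The two terms must nearly cancel there. Taking logarithms of their moduli, we obtain real measurable functions $U,V$ such that
$$|U(x+\gamma_i(t)e_i)-V(x+\gamma_j(t)e_j)+(c_i-c_j)\log t|\le\delta:=K^{O(1)-C}\tag{10}$$
on a set of $(x,t)$ of measure $\gg1/K$.

Majorise the indicator of (10) by a Fejér kernel, and apply Plancherel's theorem in $x$. The measure of this set is then
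$$\ll\delta\int_{|\tau|\le1/\delta}\ \sup_{\lambda,\lambda'\in\mathbb R}\Big|\int_{1/2}^1\exp\big(\mathrm i(\lambda t^{c_i}+\lambda't^{c_j}+\tau(c_i-c_j)\log t)\big)\,dt\Big|\,d\tau.$$
The first three derivatives of $(t^{c_i},t^{c_j},\log t)$ are linearly independent at every point. By van der Corput's lemma, the inner integral is $O(|\tau|^{-1/3})$. So the measure is $O(\delta^{1/3})$, a contradiction for $C$ big enough. ∎

## 7. The structured case

**Proposition 12.** Let $B_0=2C_0^k$ and $0<\epsilon<1/B_0$. If $f_i$ is $(i,\epsilon)$-structured for every $i\ge1$, $f_0$ is 1-bounded and $|u|\le N^{-B_0\epsilon}$, then $\Lambda^{m,u}(\mathbf f)$ is not large.

*Proof.* Subdivide so that all cells have the same length $\rho$. Suppose that all the nilfunctions have step at most $r\ge1$, and that $\Lambda^{m,u}(\mathbf f)$ is large. Put
$$\rho_*=\rho\quad\text{if }r\ge k-1,\qquad\rho_*=\rho^{C_0}\quad\text{if }r<k-1.$$
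We construct a structured tuple of step at most $r-1$, with cells of length $\rho_*/Q$, for which $\Lambda^{m,u}$ is still large.

This suffices. The second case occurs at most $k-2$ times, so Lemma 11 applies throughout the iteration. At step zero, $f_m$ is constant on cells of length at least $N^{-C_0^k\epsilon}/Q$. Then $\|f_m-f_m(\cdot+ue_m)\|_1$ is negligible, a contradiction.

By (N2) and pigeonholing, we may assume that the function $F$ on each cell has a vertical frequency $\chi$ on $G_{(r)}$. Let $\delta=|\Lambda^{m,u}(\mathbf f)|$, which is still large. Call a cell *good* if there is a possibly empty set of horizontal characters $\eta$, of size at most $Q_1$, such that:

- $|(\eta\circ g)'|\le Q_2/\rho_*$ on the cell, for each $\eta$;
- $\chi$ vanishes on $G'_{(r)}$, where $G'$ is their joint kernel.

The thresholds $Q_1,Q_2$ are quantities of the form $Q$, chosen below.

**Bad cells can be discarded.** Choose $\ell=\rho/Q$ so that the irregular pairs have measure at most $\delta/100$. Consider a regular pair $(x,I)$ for which the mean of $\prod_{i\ge1}f_i(x+\gamma_i(n/N)e_i)$ over $n\in NI$ has modulus at least $\delta/100$.

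Write $G^i,g_i,\chi_i$ for the data of its $k$ cells. After Taylor expansion of the $\gamma_i$, the product is a nilsequence on $\prod_iG^i$ with vertical frequency $\sum_i\chi_i$. If this frequency is zero, all $k$ cells are good.

Otherwise apply (N4). Put $V_i=G^i/[G^i,G^i]$, and let $\mathcal H\subset\bigoplus_iV_i^*$ be the span of the resulting characters. Then
$$\sum_i\chi_i([v_{1,i},\dots,v_{r,i}])=0\qquad\text{for all }v_1,\dots,v_r\in\mathcal H^\perp.\tag{11}$$
We select a list of characters $\eta=(\eta_1,\dots,\eta_k)\in\mathcal H$ such that, for each $i$, the components $\eta_i$ satisfy the second condition for a good cell.

If $r<k-1$, take the characters given by (N4). A vector in $V_i$ killed by all their $i$-th components lies in $\mathcal H^\perp$. So (11) gives the condition.

If $r\ge k-1$, let $\mathcal H_{ij}=\mathcal H\cap(V_i^*\oplus V_j^*)$ for $i\ne j$. By Cramer's rule, this space is spanned by integer combinations of the characters from (N4) with coefficients at most $Q$. Take these spanning sets for all pairs $i,j$.

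Suppose that $w_1,\dots,w_r\in V_i$ are killed by all the $i$-th components. For each $l$ and each $j\ne i$, the vector $(w_l,0)\in V_i\oplus V_j$ annihilates $\mathcal H_{ij}$. It therefore extends to a vector $v_l\in\mathcal H^\perp$. Since $r\ge k-1$, we can choose $j=j(l)$ so that every $j\ne i$ occurs. All terms of (11) except the $i$-th then vanish, and $\chi_i([w_1,\dots,w_r])=0$, as required.

In both cases the selected characters have size at most some $Q_1$. It remains to check the derivative condition.

In Mal'cev coordinates, each $\eta$ is an integer vector, and there are at most $Q$ possible vectors. Each vector defines functions $\phi_i=\eta_i\circ g_i$ on all cells, if we ignore coordinates beyond $\dim V_i$. These are piecewise polynomials with $|\partial_i\phi_i|\le QN^A$. By (N4), a pair for which $\eta$ is selected is $Q$-resonant for them.

Apply Lemma 11 to each vector, using part (a) if $r<k-1$ and part (b) otherwise. Take $K$ so big that the union of the exceptional sets has measure at most $\delta/100$, and put $Q_2=K^C$. Outside this union, every pair under consideration has $k$ good cells.

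Thus setting each $f_i$ to zero on its bad cells changes $\Lambda(\mathbf f)$ by at most $\delta/10$. Goodness is invariant under translation, so the same argument applies to the tuple with $f_m$ translated by $ue_m$. Hence $\Lambda^{m,u}$ remains large.

**Good cells have lower step.** On a good cell, take the characters $\eta$ to be linearly independent. Choose vectors $Z_\eta$ in the Lie algebra, of size at most $Q$, dual to them. Subdivide the cell into intervals of length $\rho_*/Q_3$.

Consider one interval, with left endpoint $y_0$. Multiplying $g$ on the right by an element of $\Gamma$, assume that $g(y_0)$ has size at most $Q$. Put
$$z(y)=\exp\sum_\eta\big(\eta(g(y))-\eta(g(y_0))\big)Z_\eta,\qquad g^\flat(y)=g(y_0)^{-1}z(y)^{-1}g(y).$$
Then $g^\flat$ is a polynomial path in $G'$ of degree $O(1)$ and speed at most $QN^A$. Also $z(y)$ is within $Q/Q_3$ of the identity, with $Q$ independent of $Q_3$. Therefore
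$$F(g(y)\Gamma)=F(g(y_0)g^\flat(y)\Gamma)+O(Q/Q_3).$$
The function $F(g(y_0)\,\cdot)$ on $G'/(G'\cap\Gamma)$ is invariant under $G'_{(r)}$. By (N1), the main term is a nilfunction on $G'/G'_{(r)}$, which has step at most $r-1$. Taking $Q_3$ big enough completes the construction. ∎

## 8. Proof of Theorem 4

We prove the following assertion.

> There is $B$, depending only on $A$ and the $c_i$, such that $\Lambda^{m,u}(\mathbf f)$ is not large whenever $\mathbf f$ has type $(R,\mathbf a,\epsilon)$, $\epsilon<1/B$, $m\le k$ and $|u|\le N^{-B\epsilon}$.

Induct on $|R|$, and then on $\sum_i\lceil2a_i/\kappa\rceil$. These integers take finitely many values, so we may increase $B$ at each stage. We always take $B\ge1/\kappa$. The case $R=\emptyset$ is Proposition 12. Let $B'$ work for all earlier cases.

Suppose that all $a_i<1$. By Proposition 10 and Lemma 9(i), a large $\Lambda^{m,u}$ stays large when some $f_j$, $j\in R$, is replaced by a $(j,2\epsilon)$-structured function. So $B=2B'$ works.

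Otherwise, choose $j$ with $a_j\ge1$ maximal. By Corollary 8(a), slot $j$ is controlled at $b=a_j-\kappa/2$.

Let $\mathbf g$ have the type obtained by lowering $a_j$ to $b$, and suppose that $\Lambda(\mathbf g)$ is large. By induction, $|\Lambda^{j,v}(\mathbf g)|\le|\Lambda(\mathbf g)|/2$ for all $|v|\le N^{-B'\epsilon}$, once $N$ is big enough. Averaging over $v$ shows that $\|\sigma_{j,B'\epsilon}*g_j\|_2^2$ is large. So slot $j$ is controlled at $B'\epsilon$ in the lowered type.

Lemma 9(ii) now replaces $f_j$ by a $(j,B'\epsilon)$-structured function. So $B=(B')^2$ works, and the assertion is proved.

Theorem 4 follows on taking $R=[k]$, $a_i=A$ and $\epsilon=\min(\alpha,1/2)/B$. ∎

## 9. Proofs of the main results

**Proof of Theorem 2.** Fix an integer $A\ge\max_ic_i+2$. Let $\mathcal E(M)=\exp(-(\log M)^c)$, where $c<1$ is given by Theorem 4 with $\alpha=1/4$. We first show that, for functions as in Theorem 4 and $0<|u|\le1/2$,
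$$|\Lambda_N^{m,u}(\mathbf f)|\ll\mathcal E(\min(N,1/|u|)).\tag{12}$$

If $|u|\le N^{-1/4}$, this follows from Theorem 4. Otherwise, Theorem 4 lets us replace each $f_i$ by $\sigma_{i,1/4}*f_i$, at a cost $O(\mathcal E(N))$. The new functions are $2N^{1/4}$-Lipschitz in their own variables. For them, $\Lambda_N$ and $\Lambda_{\sqrt N}$ are Riemann sums for the same integral, and they differ by $O(N^{-1/4})$.

Repeat this until we reach $N_*$ with $|u|\le N_*^{-1/4}$. Then $N_*>|u|^{-2}$, and the total is $\ll\sum_{j\ge0}\mathcal E(N_*^{2^j})\ll\mathcal E(N_*)$. This proves (12).

Now let $\tilde{\mathcal A}_N$ be the part of $\mathcal A_N$ with $n>N/2$. Let $f_0$ be 1-bounded on $Y$, and let $0<\delta<1$. For $x\in[-1,3)^k$, put $z(x)=(\lfloor N^{c_i}x_i\rfloor)_i$. Write $T^z=\prod_iT_i^{z_i}$, and let
$$S=\{x\in[0,1)^k:\{N^{c_i}x_i\}<\delta\text{ for all }i\}.$$
This set has measure $\gg\delta^k$. For $y\in Y$, define functions on $X$ by
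$$F_0(x)=1_S(x)f_0(T^{z(x)}y),\qquad F_i(x)=f_i(T^{z(x)}y)\quad(i\ge1).$$
For $i\ge1$, averaging $F_i$ over a segment of length $N^{-c_i-1}$ in direction $e_i$ changes it by $O(1/N)$ in $L^1$. So (12) applies to these functions with $u=hN^{-c_m}$. Translation by $ue_m$ adds $he_m$ to $z$.

For $x\in S$ we have
$$z(x+\gamma_i(n/N)e_i)=z(x)+\lfloor n^{c_i}\rfloor e_i$$
unless $\{n^{c_i}\}\ge1-\delta$. By the van der Corput and Erdős–Turán inequalities, the exceptional $n$ have proportion $O(\delta+N^{-c'})$ for some $c'>0$. Integrating (12) over $y$ and dividing by the measure of $S$, we get
$$\Big|\int f_0\,\tilde{\mathcal A}_N(f_1,\dots,f_m-f_m\circ T_m^h,\dots,f_k)\,d\mu\Big|\ll\delta^{-k}\mathcal E(M)+\delta+N^{-c'}.$$
Choose $\delta=\mathcal E(M)^{1/(k+1)}$, and take the supremum over $f_0$. After decreasing $c$, this proves the theorem for $\tilde{\mathcal A}_N$.

Finally, $\mathcal A_N=\sum_{j\ge0}2^{-j}\tilde{\mathcal A}_{N/2^j}$, and we may assume $M\ge4$. For $2^j\le M^{1/(2+2c_m)}$, apply the bound just proved with $\sqrt M$ in place of $M$. Bound the other terms trivially. ∎

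**Proof of Theorem 1.** We may assume that all $p_i$ are finite. Put $1/p=\sum_i1/p_i$, so that $p>1$. The maximal operator
$$\mathcal M_if=\sup_N\frac1N\sum_{n\le N}|f|\circ T_i^{\lfloor n^{c_i}\rfloor}$$
is bounded on $L^p$ ([W]; [O, Corollary 1.4]). Hölder's inequality gives $\sup_N|\mathcal A_N|\le\prod_i(\mathcal M_i|f_i|^{p_i/p})^{p/p_i}$. Hence
$$\Big\|\sup_N|\mathcal A_N(f_1,\dots,f_k)|\Big\|_p\ll\prod_i\|f_i\|_{p_i}.$$

It therefore suffices to treat dense classes of functions. By the mean ergodic theorem and multilinearity, we may assume that each $f_i$ is either bounded and $T_i$-invariant, or equal to $g-g\circ T_i$ with $g$ bounded. If all are invariant, the result is immediate.

Otherwise the claimed limit is zero. Theorem 2, with $h=1$ and $M=N^{\min(1,c_1,\dots,c_k)}$, gives $\|\mathcal A_N\|_1\ll\exp(-(\log N)^{c'})$ for some $c'>0$. This is summable along $N=\lfloor\lambda^j\rfloor$ for each $\lambda>1$. So the averages tend to zero almost everywhere along that sequence. Since the functions are bounded, $\limsup_N|\mathcal A_N|\ll\lambda-1$ almost everywhere. Let $\lambda\downarrow1$ along a sequence. ∎

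**Proof of Corollary 3.** We use Bourgain's energy pigeonholing. Embed $E$ in $(\mathbb Z/M'\mathbb Z)^k$, where $M'\in[2M,4M)$ is a power of 2, and let $T_i$ be the coordinate shifts. Let $f=1_E$ have mean $\alpha>0$. Let $P_{i,H}$ be the average of $T_i^h$ over $|h|\le H$.

Put $\delta=c'\alpha^{k+1}$ and $K=\exp((\log(1/\delta))^{C})$, with $c'$ small and $C$ big. For $N\ge K$, Theorem 2 lets us replace the $i$-th input of $\int f\,\mathcal A_N(f,\dots,f)$ by $P_{i,N^{c_i}/K}f$, with error $O(\delta)$.

Take $N_l=K^{Cl}$. By Plancherel's theorem and lacunarity,
$$\sum_l\sum_i\|P_{i,N_l^{c_i}/K}f-P_{i,KN_l^{c_i}}f\|_2^2\ll1.$$
So there is $N=N_l$, with $1\le l\le\delta^{-2}$, for which all $k$ differences have norm $O(\delta)$. The function $P_{i,KN^{c_i}}f$ changes by $O(1/K)$ under shifts of size at most $N^{c_i}$ in direction $e_i$. Hence
$$\int f\,\mathcal A_N(f,\dots,f)=\int f\prod_iP_{i,KN^{c_i}}f+O(\delta).$$

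Suppose that $KN^{c_i}\le M$ for all $i$. Then $P_{i,KN^{c_i}}f\gg\mathbb E(f\mid\mathcal B_i)$, where $\mathcal B_i$ is a partition into dyadic segments. Since $\int_E1/\mathbb E(f\mid\mathcal B_i)\le1$, Hölder's inequality shows that the main term is $\gg\alpha^{k+1}$. This produces a configuration in $E$, and it does not wrap around.

So $KN^{c_i}>M$ for some $i$. Therefore $\log M\ll\delta^{-2}\log K\ll\alpha^{-O(1)}$. ∎
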